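\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathbb O}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\bS}{\mathbf S}
\newcommand{\bG}{\mathbf G}
\newcommand{\n}{\mathsf n}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Spec}{Spec}
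\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title{Limit linear series on arbitrary nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Eisenbud--Harris theory of limit linear series to all complex nodal curves. A limit linear series is a collection of linear series on the components which satisfies the classical inequalities at the nodes and has trivial monodromy around the cycles of the dual graph. We construct a moduli space of these objects, projective over the whole moduli space of stable curves, and prove the dimension bound and the smoothing theorem for every dual graph and every rank. As an application, we determine all limits of linear series along a very general smoothing of a cycle of elliptic curves. We also show that exact linked series, which record the limits in all multidegrees, satisfy the smoothing theorem in rank at most two, but not in general.
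\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper addresses the following question: which data on a nodal curve are limits of linear series on smooth curves degenerating to it? We give an answer for every dual graph, in the same form as the one Eisenbud and Harris gave when the dual graph is a tree.

A linear series of degree $d$ and rank $r$ on a smooth curve of genus $g$ is a line bundle of degree $d$ with an $(r+1)$-dimensional space of sections. Such series are expected to depend on
\[
\rho:=g-(r+1)(g-d+r)
\]
parameters. For curves of compact type, Eisenbud and Harris~\cite{EH86} defined a limit linear series as a collection of linear series on the components, subject to inequalities at the nodes. Every limit is of this form. Their \emph{smoothing theorem} gives a converse wherever the space of limit linear series has dimension $\rho$, and it is the source of most existence results obtained from the theory. A universal moduli space over the locus of curves of compact type is constructed in~\cite{LO19}.

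The extension to all stable curves has been open since then. In rank one there are the admissible covers of~\cite{HM82}, and the lifting theorems of~\cite{ABBR15,LM18}. Limits of the canonical series are described, under genericity assumptions, in~\cite{EM02,AEG25}. Amini and Baker~\cite{AB15} and Osserman~\cite{Oss19} gave definitions for all nodal curves and proved specialization theorems. Osserman proved a smoothing theorem for curves of \emph{pseudocompact type}, those whose dual graph becomes a tree when parallel edges are merged. He and Zhang~\cite{HZ} obtained further special cases.

Amini and Esteves~\cite{AE20,AE24} proposed to keep all the limits of a linear series at once, and organized them by Voronoi and polymatroid tilings, with a view to a moduli space. The resulting quiver representations are the linked nets of~\cite{ESV}. Battistella, Carocci and Wise~\cite{BCW26} have announced a logarithmic approach. To our knowledge, no smoothing theorem for all nodal curves was available in any rank $r\geq2$.

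The difficulty is the following. To prove a smoothing theorem one adds base points, places the series in a degeneration of a Grassmann bundle, and counts the equations needed to remove the base points. This requires that no component of the degeneration be contained in the special fiber. For general graphs, the degenerations defined by linear algebra are not known to have this property, and we will see that it can fail. We therefore reverse the procedure. We first find an intrinsic description of the data that become limits after adding base points, and take it as the definition.

\subsection{Overview of the results}
Let $X$ be a nodal curve with dual graph $G=(V,E)$. Near the node $e$, a smoothing of $X$ over $\C[[t]]$ has an equation $xy=q_e$. The collection $q$ of the leading terms of the $q_e$ is the \emph{type} of the smoothing. Unless $G$ is a tree, the limits depend on it.

A \emph{prelimit series} consists of spaces $W_v$ of rational functions on the components and a zero-cycle on $X$, subject to the Eisenbud--Harris inequalities. Suppose these are equalities. At a node $e=uv$, choose bases of $W_u$ and $W_v$ adapted to the orders $a_0<\dots<a_r$ at the two branches. The relation $x^{a_i}=q_e^{a_i}y^{-a_i}$ suggests identifying $W_u$ with $W_v$, over the field of Puiseux series, through the matrix $\diag(q_e^{a_i})$. We say the series has \emph{trivial monodromy} if the bases can be perturbed, by terms vanishing at $t=0$, so that these identifications compose to a scalar around every cycle of $G$. A \emph{limit linear series of type $q$} is a prelimit series which acquires this form after chains of rational curves are inserted at the nodes; see Definition~\ref{def:lls}.

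\medskip
\noindent\textbf{Theorem A.} \emph{Let $g\geq2$. There is a Deligne--Mumford stack $\ol{\mathcal G}{}^r_d$, projective over $\ol{\mathcal M}_g$, whose points over a stable curve $X$ are the limit linear series on $X$ of degree $d$ and rank $r$, of all types. If $X$ is smooth or of compact type, these are the linear series or the Eisenbud--Harris limit linear series on $X$. Every irreducible component of $\ol{\mathcal G}{}^r_d$ has dimension at least $3g-3+\rho$.}

\medskip
\noindent\textbf{Theorem B} (Smoothing theorem). \emph{Let $X$ be any nodal curve, occurring as a fiber in a family over a smooth curve whose other fibers are smooth. Let $q$ be the type of this smoothing. The limit linear series of type $q$ form a projective variety $G^r_d(X,q)$, which contains all limits of linear series along the family. It has dimension at least $\rho$ at every point, and every point at which it has dimension $\rho$ is a limit.}

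\medskip
Theorem~\ref{thm:moduli} gives a version over any normal base, which also applies when $\rho<0$. Both theorems rest on the following characterization. Call an effective divisor $A$ on the smooth locus of $X$ \emph{large} if on each component $X_v$ we have $\deg A>(r+1)\max(0,\deg\omega_X|_{X_v})$.

\medskip
\noindent\textbf{Theorem C.} \emph{Fix a smoothing of $X$ of type $q$ and a large divisor $A$. A prelimit series $\g$ is a limit linear series of type $q$ if and only if the series $\g+A$, obtained by adding the base points $A$, is a limit along the smoothing.}

\medskip
Thus ours is the smallest class of prelimit series which contains all limits and is stable under removing base points.

Around a single cycle, the monodromy condition is decided by a combinatorial rule in the affine Weyl group (Proposition~\ref{prop:fold}). For an arbitrary graph we obtain a second smoothing theorem, which uses only this rule on a basis of cycles (Theorem~\ref{thm:cycles}). The rule also gives a Brill--Noether theorem. The curves in it are not of pseudocompact type when $g\geq4$.

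\medskip
\noindent\textbf{Theorem D.} \emph{Let $X$ be a cycle of $g-1$ elliptic curves, on each of which the two branches differ by a nontorsion point. Let $q_e=c_et^{\ell_e}$, with arbitrary positive integers $\ell_e$ and very general $c_e\in\C^*$. Then, for all $r$ and $d$, the variety $G^r_d(X,q)$ has dimension at most $\rho$, and is empty if $\rho<0$. Hence the limits of linear series along a family of type $q$ are exactly the limit linear series of type $q$.}

\medskip
Finally, we return to the collection of all limits in a regular smoothing. It is modeled by the \emph{exact linked series} of~\cite{Oss14,ESV}, recalled in Section~\ref{sec:linked}, in which no monodromy condition is imposed.

\medskip
\noindent\textbf{Theorem E.} \emph{Fix a regular smoothing of a nodal curve $X$ with smooth components.}
\begin{enumerate}
\item \emph{If $r\leq2$, or if $X$ has at most four components, then every exact linked series whose deformation space has dimension $\rho$ is smoothable.}
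\item \emph{If $X$ has five components, then it carries an exact linked series of rank $8$ which is not smoothable, although its deformation space is smooth of dimension $\rho$.}
\end{enumerate}

\medskip
We point out the limits of these results. We work over $\C$, and our moduli spaces carry their seminormal structure, as Chow varieties do. As in compact type, a limit linear series need not be a limit where the dimension exceeds $\rho$. When cycles of $G$ share edges, trivial monodromy is the solvability of a system of matrix equations, for which we have no combinatorial criterion. We do not know whether Theorem~E(1) extends to $3\leq r\leq7$.

Several ideas come from earlier work. Adding and removing base points is the method of~\cite{EH86,Oss19}, and the finiteness of the Wronski map goes back to~\cite{EH83}. Configurations of lattices are used to study degenerations in~\cite{Fal01,HZ,AE24}. The vector bundle of Section~\ref{sec:limits} is close in spirit to those of~\cite{BCW26}. The folding rule is that of~\cite{GL05,KM08,PRS09}, with torus coordinates retained. Lemma~\ref{lem:pd} adapts the poset resolutions of~\cite{Per13}.

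\subsection{Content of the paper}
Section~\ref{sec:def} contains the definitions. Theorem~C is proved in Section~\ref{sec:limits}, and Theorems~A and~B in Section~\ref{sec:moduli}. Section~\ref{sec:cycles} treats cycles and proves Theorem~D. Section~\ref{sec:linked}, which is independent of Sections~\ref{sec:def}--\ref{sec:cycles}, proves Theorem~E.

\subsection{Convention}
A variety is a reduced separated scheme of finite type over $\C$, and points are closed. Nodal curves are connected and projective, and families of them are flat and projective. We put $m:=r+1$ and $R:=\C[[t]]$. The field of Puiseux series in $t$ is $\K$, and $\OO$ is its valuation ring.

Dual graphs may have loops. We write $X_v$ for the normalization of the component $v$, and $\E$ for the set of oriented edges. For $e=uv\in\E$, the reverse edge is $\ol e$, the node is $N_e$, and $p_e\in X_u$ is the branch at the tail. We fix a local parameter $z_e$ at each $p_e$.

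\section{Limit linear series}\label{sec:def}

\subsection{Prelimit series}
For $f=(f_v)\in\prod_v\C(X_v)^*$, let $\dv(f)$ be the pushforward to $X$ of the divisors of the $f_v$. Given $m$-dimensional subspaces $W_v\subset\C(X_v)$ and $e=uv\in\E$, let $a_0(e)<\dots<a_r(e)$ be the orders at $p_e$ of the nonzero elements of $W_u$.

\begin{defi}[Prelimit series]
A \emph{prelimit series} of degree $d$ and rank $r$ on $X$ is a pair $\g=(D,(W_v))$, where $D$ is a zero-cycle of degree $d$ on $X$, such that:
\begin{itemize}
\item $\ord_x(w)+D(x)\geq0$ for each $w\in W_v$ and each point $x\in X_v$ which is not a branch;
\item $a_i(e)+a_{r-i}(\ol e)+D(N_e)\geq0$ for each $e\in\E$ and each $i$.
\end{itemize}
We identify $(D,(W_v))$ with $(D-\dv(f),(f_vW_v))$. The $W_v$ are the \emph{aspects}. The series is \emph{refined} if the inequalities at the nodes are all equalities.
\end{defi}

On a smooth curve this is a linear series. For $A$ effective and supported in the smooth locus, put $\g+A:=(D+A,(W_v))$. A smooth point $x$ is a \emph{base point} if $\g-x$ is still a prelimit series.

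The Wronskians of bases of the $W_v$ form a rational section $\Wr$ of $\omega_X^{\otimes\binom m2}$. The \emph{ramification cycle} is
\[
\Ram(\g):=mD+\dv(\Wr),\qquad\text{of degree }\ \delta:=md+mr(g-1).
\]
Its multiplicity at $N_e$ is $\sum_i\bigl(a_i(e)+a_{r-i}(\ol e)+D(N_e)\bigr)$. So it is effective, and $\g$ is refined exactly when it avoids the nodes.

Let $x\in X_v$ be a smooth point of $X$ outside $\Ram(\g)$, and $z$ a local parameter at $x$. Represent $\g$ with $D(x)=0$. Then the Wronskian $\Wr_z$ with respect to $d/dz$ is a unit at $x$. The subspace $\Wr_z^{-1/m}W_v\subset\C[[z]]$ does not depend on any choice, and it has a unique basis of the form
\begin{equation}\label{eq:basis}
y_i=z^i+O(z^m),\qquad i=0,\dots,r.
\end{equation}
We call the Taylor coefficients of the $y_i$ the \emph{local invariants} of $\g$ at $(x,z)$. They are universal polynomials in $\Wr_z(x)^{-1}$ and the Taylor coefficients of a basis of $W_v$.

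\begin{lemma}\label{lem:det}
Two prelimit series are equal if they have the same ramification cycle and, on each component, the same local invariants at one point.
\end{lemma}

\begin{proof}
The ratios $y_i/y_0$ are expansions of rational functions which span $W_v$ up to a common factor. So we may assume the aspects agree. Then $mD=\Ram(\g)-\dv(\Wr)$.
\end{proof}

\subsection{Expansions}
An \emph{expansion} $\wt X\to X$ replaces some nodes by chains of projective lines. Each line comes with a coordinate $z$ having the nodes at $0$ and $\infty$, where we use the parameters $z$ and $1/z$. The \emph{contraction} of a prelimit series on $\wt X$ is obtained by pushing $D$ forward and forgetting the aspects on the lines.

On a line we may assume that $D$ vanishes on $\C^*$. The aspect then consists of Laurent polynomials, with orders $b_0<\dots<b_r$ at $0$ and degrees $a_0<\dots<a_r$. A dimension count gives a nonzero element of order at least $b_i$ and degree at most $a_i$, so $b_i\leq a_i$. Hence the contraction is a prelimit series. Its ramification cycle is the pushforward of the original one. The aspect has $\sum(a_i-b_i)$ ramification points on $\C^*$, and if there are none it is spanned by the monomials $z^{a_i}$.

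\subsection{Monodromy}
A \emph{type} for $X$ is a family $q=(q_e)_{e\in E}$ of nonzero elements of the maximal ideal of $\OO$. Only their leading terms will matter. A type $\wt q$ for $\wt X$ \emph{refines} $q$ if its product along the chain over each $N_e$ has the same leading term as $q_e$.

Let $\g$ be refined and $e=uv\in\E$. A \emph{frame} at $e$ is an isomorphism $h_e\colon\C^m\to W_u$ taking the $i$-th basis vector to a function with leading term $z_e^{a_i(e)}$. Frames are unique up to right multiplication by the group $U$ of lower unitriangular matrices. A \emph{lifted frame} is an isomorphism $\wt h_e\colon\OO^m\to W_u\otimes\OO$ which reduces to a frame. Given lifted frames, put
\begin{equation}\label{eq:T}
T_e:=\wt h_{\ol e}\,J\Delta_e\,\wt h_e^{-1}\colon W_u\otimes\K\longrightarrow W_v\otimes\K,\qquad
\Delta_e:=\diag\bigl(q_e^{a_0(e)},\dots,q_e^{a_r(e)}\bigr),
\end{equation}
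where $J$ is the antidiagonal permutation matrix. Since $\g$ is refined, $T_{\ol e}$ is a scalar multiple of $T_e^{-1}$.

\begin{defi}[Limit linear series]\label{def:lls}
A refined prelimit series has \emph{trivial monodromy} for $q$ if there are lifted frames such that the composition of the $T_e$ along every closed path in $G$ is a scalar.

A prelimit series on $X$ is a \emph{limit linear series of type $q$} if it is the contraction of a refined series on an expansion which has trivial monodromy for a type refining $q$.
\end{defi}

These notions do not depend on the representative of $\g$, and are not affected by base points or by reparametrizing $t$. Trivial monodromy says that the $W_v$ are reductions of lattices in a single $\K$-vector space, with adjacent lattices in the relative position dictated by the node.

\begin{lemma}\label{lem:sub}
Let $\g$ be refined.
\begin{enumerate}
\item Every map of the form \eqref{eq:T} can be obtained from lifts of any prescribed frames.
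\item Let $\wt X$ be an expansion and $\wt q$ a type refining $q$. Then $\g$ is the contraction of a unique series $\wt\g$ on $\wt X$, which is refined. It has trivial monodromy for $\wt q$ if and only if $\g$ has for $q$.
\end{enumerate}
In particular, a refined series is a limit linear series exactly when it has trivial monodromy.
\end{lemma}

\begin{proof}
Write $\equiv$ for congruence modulo the maximal ideal of $\OO$. If $u\in U$, then $\Delta_eu\Delta_e^{-1}\equiv1$. So replacing $\wt h_e$ by $\wt h_eu$ can be compensated by changing the lift of $h_{\ol e}$. The same holds with $e$ and $\ol e$ exchanged. This proves (1).

For (2), it suffices to insert one line, with $q_e=q'q''$. The series $\wt\g$ has no ramification on that line, so its aspect there is spanned by the monomials $z^{a_i(e)}$. By (1), the maps obtained by crossing the two new nodes are those of the form
\[
\wt h_{\ol e}\,J\,\Delta''\kappa\Delta'\,\wt h_e^{-1},\qquad \kappa\equiv1,
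\]
where $\Delta''\Delta'=\Delta_e$. Write $\kappa=\kappa^-\kappa^+$ with $\kappa^\pm\equiv1$, where $\kappa^-$ is lower and $\kappa^+$ upper triangular. Then $\Delta''\kappa^-\Delta''^{-1}\equiv1$ and $\Delta'^{-1}\kappa^+\Delta'\equiv1$. So $\kappa$ can be absorbed in the lifted frames, and we get exactly the maps \eqref{eq:T}.
\end{proof}

\begin{prop}\label{prop:ct}
If $G$ is a tree, the limit linear series of any given type are the crude limit linear series of Eisenbud and Harris.
\end{prop}

\begin{proof}
Given $v$, represent a prelimit series so that $D$ avoids the nodes and has degree $0$ on all components other than $X_v$. By induction from the leaves, $a_0(e)\geq0$ for all $e$ pointing away from $v$. So $W_v$ is a linear series of degree $d$ on $X_v$. Passing to a neighbor of $v$ shifts the orders at their common node by $\mp d$, so our inequalities are those of~\cite{EH86}.

It remains to see that every prelimit series is a limit linear series. At the node $e$ put $a_i:=a_i(e)$ and $b_i:=-a_{r-i}(\ol e)-D(N_e)\leq a_i$. Insert a line, meeting $p_e$ at $\infty$, with aspect spanned by the $z^{b_i}(1+z)^{a_i-b_i}$. The resulting series is refined, and on a tree the monodromy condition is empty.
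\end{proof}

\section{Limits and base points}\label{sec:limits}

\subsection{The limit of a linear series}
Let $\X$ be a smoothing of $X$, that is, a family over $R$ with special fiber $X$ and smooth generic fiber. The completed local ring at $N_e$ is $R[[x,y]]/(xy-q_e)$, with $x,y$ lifting $z_e,z_{\ol e}$. The leading term of $q_e$ is independent of the lifts. This defines the type $q$ of $\X$.

Let $(L,W)$ be a linear series on $\X_\K$. Choose $n\geq2$ so that it is defined over $K:=\C((\tau))$, where $\tau:=t^{1/n}$. Let $\wt\X$ be the minimal resolution of $\X\otimes\C[[\tau]]$. Its special fiber $\wt X$ is an expansion with smooth components. Its type refines $q$ and consists of uniformizers of $K$.

Extend $L$ to a line bundle $\cL$ on $\wt\X$. For each component $X_v$ of $\wt X$, let $\Lambda_v\subset W$ be the lattice of sections with no pole along $X_v$. Then $W_v:=\Lambda_v/\tau\Lambda_v$ is an $m$-dimensional space of rational sections of $\cL|_{X_v}$, regular away from the nodes. Divide by a rational section of $\cL|_{\wt X}$ which is invertible at the nodes, with divisor $D$. We obtain a pair $\wt\g=(D,(W_v))$.

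\begin{prop}\label{prop:limit}
The pair $\wt\g$ is a prelimit series, and its contraction $\g$ has the following properties.
\begin{enumerate}
\item $\Ram(\g)$ is the specialization of the ramification divisor of $(L,W)$.
\item Let $\sigma$ be a section of $\X$ through a smooth point of $X$ outside $\Ram(\g)$, and $z$ a fiberwise parameter along $\sigma$. The local invariants of $(L,W)$ at $(\sigma,z)$ lie in $\OO$ and reduce to those of $\g$.
\item $\g$ is independent of all choices, and is a limit linear series of type $q$.
\end{enumerate}
\end{prop}

We call $\g$ the \emph{limit} of $(L,W)$.

\begin{proof}
Consider a node $e=uv$ of $\wt X$ with equation $xy=\pi$, where $\pi$ is a uniformizer and $X_u=\{y=0\}$. Choose a basis $(w_i)$ of $\Lambda_u$ and integers $b_0\leq\dots\leq b_r$ such that $(\pi^{-b_i}w_i)$ is a basis of $\Lambda_v$. In a local trivialization of $\cL$,
\begin{equation}\label{eq:local}
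w_i=x^{b_i}\phi_i,\qquad \pi^{-b_i}w_i=y^{-b_i}\phi_i,\qquad\phi_i\in\C[[x,y]].
\end{equation}
Hence $a_i(e)\geq b_i$ and $a_{r-i}(\ol e)\geq-b_i$, so $\wt\g$ is a prelimit series.

The Wronskian of the $w_i$ with respect to $x\partial_x-y\partial_y$ is $x^{\sum b_i}\Phi$, with $\Phi\in\C[[x,y]]$. The orders of $\Phi(x,0)$ and $\Phi(0,y)$ are $\sum(a_i(e)-b_i)$ and $\sum(a_{r-i}(\ol e)+b_i)$. Their sum is both the number of ramification points specializing to the node and the multiplicity of $\Ram(\wt\g)$ there. Near a smooth point of $\wt X$ on $X_v$, the Wronskian of a basis of $\Lambda_v$ is an equation for the closure of the ramification divisor. This proves (1) and (2). Independence of the choices follows from Lemma~\ref{lem:det}.

Now take $n$ so that the ramification points are $K$-rational. As $\wt\X$ is regular, they specialize to smooth points, so $\wt\g$ is refined and $a_i(e)=b_i$. The reduction of $w_i$ has order exactly $b_i$, since otherwise $w_i,\dots,w_r$ would give $m-i$ independent functions of order greater than $a_i(e)$. So we may scale $w_i$ to have $\phi_i(0,0)=1$. Choose identifications $\Lambda_v\simeq W_v\otimes\C[[\tau]]$ reducing to the identity. By \eqref{eq:local}, the basis $(w_i)$ and the basis $(\pi^{-b_i}w_i)$ in reverse order are lifted frames. For them, each $T_e$ is the identity of $W$.
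\end{proof}

\subsection{Proof of Theorem~C}
If $\g+A$ is a limit, then it is a limit linear series by Proposition~\ref{prop:limit}, and so is $\g$.

Conversely, let $\g$ be the contraction of a refined series $(D,(W_v))$ with trivial monodromy. Choose $n$ so that its type and its lifted frames are defined over $\C[[\tau]]$, and insert further lines by Lemma~\ref{lem:sub}. After rescaling the coordinates on the lines, we may assume that the series lives on the special fiber $\wt X$ of the resolution $\wt\X$ above, and has trivial monodromy for the type of $\wt\X$.

Use the $T_e$ along a spanning tree to identify all the $W_v\otimes K$ with one space $W$. Let $\Lambda_v\subset W$ be the image of $W_v\otimes\C[[\tau]]$. Every $T_e$ is now a scalar. So at a node $e=uv$ with equation $xy=\pi$ we have bases
\[
(w_i)\ \text{ of }\Lambda_u,\qquad w_i'=\gamma\,\pi^{j-a_i(e)}w_i\ \text{ of }\Lambda_v,
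\]
with $\gamma$ a unit and $j\in\Z$ independent of $i$. Their reductions have leading terms $z_e^{a_i(e)}$ and $z_{\ol e}^{\,a_{r-i}(\ol e)}$.

\smallskip
\noindent\emph{Step 1: a vector bundle.} Let $\V$ be the sheaf of $W$-valued rational functions on $\wt\X$ which are regular on the generic fiber and lie in $\Lambda_v\otimes\cO$ at the generic point of each $X_v$. On $X_v$, away from the nodes, it equals $\Lambda_v\otimes\cO$. At the node $e$ it is free with basis
\begin{equation}\label{eq:V}
x^{\,j-a_i(e)}w_i=\gamma^{-1}y^{\,a_i(e)-j}w_i',\qquad i=0,\dots,r.
\end{equation}
So $\V$ is a vector bundle, trivial on the generic fiber.

\smallskip
\noindent\emph{Step 2: a line bundle.} The multiplication maps $W_v\otimes\C(X_v)\to\C(X_v)$ define a map $\varphi$ from $\V|_{\wt X}$ to the sheaf of rational functions on $\wt X$. The image of the $i$-th vector in \eqref{eq:V} has leading terms
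\[
z_e^{\,j}\qquad\text{and}\qquad\gamma(0)^{-1}z_{\ol e}^{\,-j-D(N_e)}
\]
on the two branches. These do not depend on $i$, so the image of $\varphi$ is invertible at the node. Let $L$ be the invertible sheaf equal to this image at the nodes and to $\cO(D)$ elsewhere. Its cycle is $D$, and $\varphi$ is a map $\V|_{\wt X}\to L$.

\smallskip
\noindent\emph{Step 3: vanishing.} We claim that $H^1(\wt X,\V^\vee\otimes L(A))=0$. Put $\omega:=\omega_{\wt X}$, fix a component $X_v$, and let $\partial$ be a local generator of $\omega^{-1}|_{X_v}$. For a local section $\eta=\sum w_i\otimes f_i$ of $\V|_{X_v}\subset W_v\otimes\C(X_v)$, where now $(w_i)$ is a basis of $W_v$, put
\[
\varphi_k(\eta):=\sum w_i\,\partial^kf_i .
\]
By \eqref{eq:V}, the operator $1\otimes\partial$ preserves $\V|_{X_v}$. So $\varphi_k$ takes values in $L|_{X_v}$.

Let $F^k$ be the common kernel of $\varphi_0,\dots,\varphi_{k-1}$. By the Leibniz rule, $\varphi_k(\eta)=(-1)^k\sum(\partial^kw_i)f_i$ on $F^k$. Hence the $F^k$ are subbundles, $F^m=0$ because the Wronskian is nonzero, and $\varphi_k$ embeds $F^k/F^{k+1}$ in $L\otimes\omega^k|_{X_v}$.

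Let $\eta$ be a global section of $\V\otimes L^{-1}\otimes\omega(-A)$ on $\wt X$. If $\eta$ is not identically zero on $X_v$, it gives a nonzero section of $\omega^{k+1}(-A)|_{X_v}$ for some $0\leq k\leq r$, vanishing wherever $\eta$ does. On a component of $X$ this is impossible, because $A$ is large. On an inserted line, $\omega^{k+1}(-A)$ is trivial, so $\eta$ vanishes on the whole line as soon as it vanishes at one point. Moving along the chains we get $\eta=0$. The claim follows by Serre duality.

\smallskip
\noindent\emph{Step 4: lifting.} Extend $L(A)$ to a line bundle $\cL$ on $\wt\X$. By Step~3, $\varphi$ lifts to a map $\V\to\cL$. On the generic fiber this is a map $W\to H^0(\cL_K)$. It sends $\Lambda_v$ to sections with no pole along $X_v$, and induces on $\Lambda_v/\tau\Lambda_v$ the given inclusion of $W_v$. So it is injective, and the linear series it defines has limit $\g+A$. \qed

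\section{The moduli space}\label{sec:moduli}

\subsection{Algebraic families}
Let $\X\to B$ be a family of nodal curves over a variety. Let $\bS:=\Sym^\delta(\X/B)$, which is projective over $B$.

\begin{defi}[Algebraic family]
Let $Y$ be a variety over $B$. An \emph{algebraic family} over $Y$ assigns to each $y\in Y$ a prelimit series $\g_y$ on the corresponding fiber of $\X$, in such a way that:
\begin{itemize}
\item $y\mapsto\Ram(\g_y)$ is a morphism $Y\to\bS$;
\item for each $y_0$, all but finitely many points $x$ of its fiber have the following property. If $\sigma$ is an \'etale-local section of $\X/B$ through $x$, and $z$ is a fiberwise parameter along $\sigma$, then each local invariant of $\g_y$ at $(\sigma,z)$ is a regular function of $y$ near $y_0$.
\end{itemize}
\end{defi}

We use the following facts on seminormality in characteristic zero; see~\cite[I.7.2]{Kol96}. The seminormalization of a variety is finite and bijective over it. A finite bijective morphism from a variety to a seminormal variety is an isomorphism. Seminormality is local for the \'etale topology.

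\begin{lemma}\label{lem:quot}
\begin{enumerate}
\item For two algebraic families, the set of $(y,y')$ with $\g_y=\g_{y'}$ is closed in $Y\times_{\bS}Y'$.
\item Suppose $Y\to\bS$ is finite. Then the set $\Sigma$ of members of the family has a unique structure of seminormal variety, finite over $\bS$, for which the tautological family is algebraic. Every algebraic family of elements of $\Sigma$ over a seminormal variety is induced by a unique morphism to $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:det}, two distinct series with the same ramification cycle differ in some local invariant at a general point of some component. This is an open condition, whence (1).

For (2), let $\mathcal R\subset Y\times_{\bS}Y$ be the closed subvariety given by (1). Let $\mathcal B$ be the sheaf on $\bS$ of functions on $Y$ whose two pullbacks to $\mathcal R$ agree. It is a coherent algebra, and its formation commutes with \'etale base change. The finite surjection $Y\to\Spec\mathcal B$ identifies points carrying the same series.

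Fix $s\in\bS$. A local invariant at a general point is regular near the finite fiber $Y_s$, so it is an \'etale-local section of $\mathcal B$ at $s$. These sections separate distinct series over $s$. Thus $\Spec\mathcal B$ has point set $\Sigma$ and carries an algebraic family. We take its seminormalization.

Given a family of elements of $\Sigma$ over a seminormal $Y'$, the closed set of (1) in $Y'\times_{\bS}\Sigma$ is finite and bijective over $Y'$. So it is the graph of a morphism. Uniqueness follows.
\end{proof}

\subsection{The dimension theorem}
Assume now that $B$ is normal and irreducible, and that the open set $B^\circ$ over which the fibers are smooth is nonempty. An \emph{arc} is a morphism $\Spec R\to B$ with generic point in $B^\circ$. It defines a smoothing of the fiber over its center. Let $\bG=\bG^r_d(\X/B)$ be the set of pairs $(b,\g)$, where $\g$ is a limit linear series on the fiber over $b$ having the type of some arc centered at $b$.

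\begin{thm}\label{thm:moduli}
The set $\bG$ is a seminormal variety, finite over $\bS$, carrying the tautological algebraic family. Each irreducible component has dimension at least $\dim B+\rho$. If the part of $\bG$ over $B-B^\circ$ has dimension less than $\dim B+\rho$ at $(b,\g)$, then $\g$ is the limit of a linear series along an arc centered at $b$.
\end{thm}

\begin{proof}
By the uniqueness in Lemma~\ref{lem:quot} and descent of finite morphisms, we may work \'etale locally on $B$. So assume there are disjoint sections $p_1,\dots,p_a$ of the smooth locus whose sum $A$ is large on every fiber, with $d':=d+a\geq2g+r$. Let $\bS':=\Sym^{\delta+ma}(\X/B)$.

\smallskip
\noindent\emph{Step 1: nonspecial series.} The linear series of degree $d'$ and rank $r$ on the smooth fibers form a Grassmann bundle $Y^\circ$ over the relative Picard variety. It is normal and irreducible, of dimension $\dim B+\rho+ma$.

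The ramification map $Y^\circ\to\bS'|_{B^\circ}$ is proper. On a connected component of one of its fibers, the local invariants at a fixed unramified point are regular, hence constant. By Lemma~\ref{lem:det} the map is finite. Let $Y'$ be the normalization of the closure of its image in the function field of $Y^\circ$. Then $Y'$ is finite over $\bS'$, and $Y^\circ$ is its part over $B^\circ$.

\smallskip
\noindent\emph{Step 2: the family over $Y'$.} Fix $(\sigma,z)$, and let $\Omega$ be the open set of $Y'$ where the ramification cycle avoids $\sigma$. The local invariants at $(\sigma,z)$ are rational functions on $Y'$. By Proposition~\ref{prop:limit}(2), they have no pole along any arc in $Y'$ with center in $\Omega$ and generic point in $Y^\circ$. Since $Y'$ is normal, they are regular on $\Omega$.

By Proposition~\ref{prop:limit} and Lemma~\ref{lem:det}, all such arcs with the same center $y$ therefore have the same limit $\g_y$. The $\g_y$ form an algebraic family. As $Y'$ is proper over $B$, its members are exactly the limits of series of degree $d'$ along arcs of $B$.

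\smallskip
\noindent\emph{Step 3: equations for a base point.} Let $p$ be one of the $p_j$. We claim that the set of $y$ such that $p$ is a base point of $\g_y$ is, \'etale locally on $Y'$, the zero set of $m$ regular functions.

Fix $y_0$. Choose $(\sigma,z)$ so that $\sigma$ avoids $\Ram(\g_{y_0})$ and meets the same component of the fiber as $p$. Both conditions persist near $y_0$. For a general series in $Y^\circ$, let $s_0,\dots,s_r$ be the basis corresponding to \eqref{eq:basis} at $(\sigma,z)$. It is well defined up to a common scalar. Such a series is unramified at $p$, because $d'\geq2g+r$.

Let $\zeta$ be an equation of $p$ on an affine open set of $\X$ containing $\Ram(\g_{y_0})$ and the point $p$ of that fiber. Then $\psi(\sum x_k):=\prod\zeta(x_k)$ is a regular function on $\bS'$ near $\Ram(\g_{y_0})$. Define rational functions on $Y'$ by
\[
F_i:=(\psi\circ\Ram)\cdot\frac{s_i(p)^m}{\Wr_\zeta(s_0,\dots,s_r)(p)},\qquad i=0,\dots,r.
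\]
The fraction is independent of the trivialization of the line bundle and of the common scalar.

Take an arc with general generic point and center $y$ near $y_0$. Let $X_v$ be the component met by $p$ and $\sigma$. Since $\sigma$ avoids $\Ram(\g_y)$, the $s_i$ can be scaled together to form a basis of $\Lambda_v$. Their Wronskian is then an equation, near $p$, of the closure of the ramification divisor. So its value at $p$ has the same valuation as $\psi\circ\Ram$, namely the intersection number of $p$ with that closure. Thus $F_i$ is a unit times $s_i(p)^m$ along the arc. It follows that $F_i$ is regular near $y_0$, and vanishes at $y$ exactly when the reduction of $s_i$ vanishes at $p$. This proves the claim.

\smallskip
\noindent\emph{Step 4: conclusion.} Let $Y\subset Y'$ be the closed set where all the $p_j$ are base points. By Step~3 and Krull's theorem, its components have dimension at least $\dim B+\rho$. By Theorem~C, the series $\g_y-A$ for $y\in Y$ are exactly the elements of $\bG$.

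Adding $mA$ is a finite injective morphism $\bS\to\bS'$. Replace $Y$ by the reduced fiber product $Y\times_{\bS'}\bS$, which is finite and bijective over it. Then the $\g_y-A$ form an algebraic family, and Lemma~\ref{lem:quot} gives the structure on $\bG$. Its construction gives a finite surjection from the seminormalization of $Y$ to $\bG$, whence the dimension bound.

Under the last hypothesis of the theorem, a component of $Y$ through a point over $(b,\g)$ cannot lie over $B-B^\circ$. So that point is the center of an arc in $Y$ with generic point in $Y^\circ$. Removing the base divisor $A$ from the generic series gives a series with limit $\g$.
\end{proof}

\begin{proof}[Proof of Theorems~A and~B]
Apply Theorem~\ref{thm:moduli} to \'etale charts of $\ol{\mathcal M}_g$. There, every type is that of an arc, up to reparametrization. The resulting varieties glue by uniqueness to a stack which is finite over the relative symmetric power of the universal curve. Together with Proposition~\ref{prop:ct}, this proves Theorem~A.

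If $B$ is a smooth curve, all arcs centered at the special point have type $q$, up to reparametrization. So the special fiber of $\bG$ is the set $G^r_d(X,q)$. It is projective and locally defined by one equation in $\bG$. Theorem~B follows from Proposition~\ref{prop:limit} and Theorem~\ref{thm:moduli}.
\end{proof}

We give $G^r_d(X,q)$ its seminormal structure. By Lemma~\ref{lem:quot}, applied over a point, this depends only on $X$ and $q$. Every type with integer exponents comes from a curve in a versal deformation of $X$, so $G^r_d(X,q)$ is defined for all of them.

\section{Monodromy around cycles}\label{sec:cycles}

In this section $r\geq1$ and $q_e=c_et^{\ell_e}$.

\subsection{The folding rule}
Let $\g$ be refined, and let $\gamma=(e_1,\dots,e_l)$ be an oriented cycle of $G$. We say $\g$ \emph{closes up along $\gamma$} if $T_{e_l}\cdots T_{e_1}$ is a scalar for some lifted frames. If no edge lies on two cycles, then different cycles involve different frames, so trivial monodromy means closing up along every cycle.

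By the Bruhat decomposition, $h_{e_{j+1}}^{-1}h_{\ol e_j}\in U\n_jU$ for a unique monomial matrix $\n_j$, independent of the frames. Concretely, the aspect between $e_j$ and $e_{j+1}$ has a basis $f_0,\dots,f_r$ with distinct orders at each of the two branches. The matrix $\n_j$ matches the two orders of each $f_i$, and its nonzero entries are the ratios $\lambda_i$ of the two leading coefficients of $f_i$.

Let $K=\C((\tau))$ with $\tau=t^{1/n}$. Let $\I\subset\GL_m(\C[[\tau]])$ be the preimage of $U$, and $\mathcal W$ the group of monomial matrices with entries of the form $c\tau^j$. Modulo constant diagonal matrices, $\mathcal W$ is the extended affine Weyl group, with length function $\len$.

Each simple reflection comes from a homomorphism $\mathrm{SL}_2(\C)\to\GL_m(K)$ which acts on two coordinates and sends upper unipotent matrices into $\I$. We write $s$ and $s^\vee(c)$ for the images of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\diag(c,c^{-1})$. We use the following form of the Iwahori--Bruhat decomposition; see~\cite{IM65,PRS09}.
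\begin{itemize}
\item $\GL_m(K)$ is the disjoint union of the $\I x\I$ for $x\in\mathcal W$.
\item $\I x\I y\I=\I xy\I$ if $\len(xy)=\len(x)+\len(y)$.
\item If $\len(xs)<\len(x)$, then $x$ conjugates the image of the lower unipotent matrices into $\I$, and
\begin{equation}\label{eq:IM}
\I x\I s\I=\I xs\I\ \cup\bigcup_{c\in\C^*}\I xs^\vee(c)\I.
\end{equation}
\end{itemize}

Consider the product
\begin{equation}\label{eq:word}
\n_l\cdot J\Delta_{e_l}\cdots\n_1\cdot J\Delta_{e_1}.
\end{equation}
Write each of its $2l$ factors as a reduced word in simple reflections and elements of length zero. Read the resulting word from left to right, keeping a running product $x$. At a letter $s$ with $\len(xs)<\len(x)$, we allow $s$ to be replaced by any $s^\vee(c)$. A word obtained in this way is a \emph{folding}.

\begin{prop}[Folding rule]\label{prop:fold}
The series $\g$ closes up along $\gamma$ if and only if, for some $n$, the word \eqref{eq:word} has a folding whose product is a scalar.
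\end{prop}

\begin{proof}
By \eqref{eq:T}, there are suitable lifted frames over $\C[[\tau]]$ exactly when the product of the double cosets of the factors of \eqref{eq:word} contains a scalar. This is the product of the double cosets of the letters. By \eqref{eq:IM}, it is the union of the double cosets of the products of the foldings.
\end{proof}

Fix a folding with scalar product. Each letter matches the coordinates on its left with those on its right. Following these matchings through the folding gives $m$ closed \emph{threads}. Link two threads if a replaced letter would have exchanged them, and call the connected components \emph{blocks}. The original word also respects the blocks. So the blocks partition each basis $f_0,\dots,f_r$ and each sequence of orders. A matrix inserted in the word \emph{preserves the blocks} if it is block diagonal for the partition at that place.

\begin{lemma}\label{lem:blocks}
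\begin{enumerate}
\item Keep the positions of the replaced letters fixed, and let the $\lambda_i$ and $c_e$ vary. The parameters of the folding can be chosen to make its product a scalar if and only if there is $\mu\in\C^*$ with
\begin{equation}\label{eq:block}
\pm\prod_{f_i\in\beta}\lambda_i\cdot\prod_{j=1}^lc_{e_j}^{\,A_\beta(e_j)}=\mu^{|\beta|}\qquad\text{for each block }\beta.
\end{equation}
Here the first product runs over all components on the cycle, $A_\beta(e)$ is the sum of the $a_i(e)$ in $\beta$, the number of threads in $\beta$ is $|\beta|$, and the signs are fixed.
\item There are $u_j,u_j'\in\I$ preserving the blocks such that $\prod_{j=l}^1u_j\n_ju_j'J\Delta_{e_j}$ is a scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
The product of the folding is diagonal, with one entry for each thread, and the powers of $\tau$ in these entries agree. The parameter $c$ of a replaced letter multiplies two linked entries by $c$ and $c^{-1}$. So the parameters change the entries of a block arbitrarily, subject to keeping their product. The coefficient of this product is the left side of \eqref{eq:block}. This proves (1).

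In $\mathrm{SL}_2$ we can write $s^\vee(c)=u^-u\,s\,u'$, with $u^-$ lower and $u,u'$ upper unipotent. At a replaced letter, therefore,
\[
xs^\vee(c)=(xu^-x^{-1})\,x\,u\,s\,u',
\]
where $xu^-x^{-1}$, $u$ and $u'$ lie in $\I$ and preserve the blocks. By induction, the scalar is the product of the original letters, with elements of $\I$ preserving the blocks inserted between them and at the ends.

The part of this product coming from one factor $x$ of \eqref{eq:word} lies in $\I x\I$ and respects the blocks. Apply the Iwahori--Bruhat decomposition to each block. By disjointness of the double cosets, this part has the form $uxu'$ with $u,u'\in\I$ preserving the blocks. A final conjugation gives (2).
\end{proof}

\subsection{Smoothing from a basis of cycles}
A refined series can be represented with $a_0(e)=0$ for all $e\in\E$. Its aspects then become linear series on the $X_v$, of certain degrees $d_v$ and with vanishing sequences $a(e)$. Let $P$ be the variety of refined series with given $d_v$ and $a(e)$. It is open in the projective variety $\ol P$ of tuples of series with at least this vanishing, which carries an algebraic family.

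The classical dimension bound~\cite{EH86} says that the aspects on $X_v$ depend on at least $\delta_v-(m^2-1)g(X_v)$ parameters, where $\delta_v$ is the degree of $\Ram(\g)$ on $X_v$. Note that $\delta-(m^2-1)g=\rho$. Hence, with $g_G$ the first Betti number of $G$, every component of $P$ has dimension at least
\begin{equation}\label{eq:dimP}
\rho+(m^2-1)g_G.
\end{equation}

Let $\mathcal H:=\GL_m^{\E}$, a smooth scheme over $R$. Fix the orders $a(e)$. For a cycle $\gamma$, formula \eqref{eq:T} gives a smooth surjective monodromy map from the generic fiber of $\mathcal H$ to $\mathrm{PGL}_m$. Let $Z_\gamma\subset\mathcal H$ be the closure of the preimage of $1$. Its special fiber has pure codimension $m^2-1$ in the special fiber $\mathcal H_0$, and consists of the reductions of its $\OO$-points. So, by Lemma~\ref{lem:sub}(1), a series closes up along $\gamma$ exactly when its frames, written in bases of the $W_v$, give a point of $Z_\gamma$.

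\begin{thm}\label{thm:cycles}
Let $T$ be a spanning tree of $G$. Let $P_T\subset P$ be the closed set of series that close up along each fundamental cycle of $T$ separately. If $P_T$ has dimension at most $\rho$ at a point $\g$, then $\g$ is a limit linear series, and it is a limit along every family of type $q$.
\end{thm}

\begin{proof}
Near $\g$, choose bases and frames algebraically. This gives a morphism $P\to\mathcal H_0$, under which $P_T$ is the preimage of the intersection $Z$ of the $Z_\gamma$ for the fundamental cycles. Let $Z'$ be a component of $Z$ through the image of $\g$. As $\mathcal H$ is regular, $Z'$ has codimension at most $(m^2-1)g_G$.

If $Z'$ were contained in $\mathcal H_0$, its codimension there would be smaller. Since $\mathcal H_0$ is smooth, \eqref{eq:dimP} would then give $\dim_\g P_T>\rho$. So $Z'$ dominates $\Spec R$, and the frames of $\g$ lift to an $\OO$-point of $Z$. Thus $\g$ has trivial monodromy.

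Let $Y$ be a component of $G^r_d(X,q)$ through $\g$. Its refined members form a dense open subset. There are countably many varieties $\ol P{}'$ as above, and each meets $Y$ in a closed set by Lemma~\ref{lem:quot}(1). So one of them contains $Y$. Since $\g$ is refined, this one is $\ol P$. The refined members of $Y$ lie in $P_T$ by Lemma~\ref{lem:sub}. Hence $\dim Y\leq\rho$, and Theorem~B applies.
\end{proof}

\subsection{Proof of Theorem~D}
The case $r=0$ is clear, so let $r\geq1$. Every limit linear series comes from a refined series on an expansion, which is again a cycle, together with a folding with scalar product. There are countably many choices for the discrete data: the expansion, the exponents of its type, the degrees and orders, the permutations underlying the $\n_j$, the integer $n$, and the positions of the replaced letters. Fix one choice that occurs. It suffices to show that, for general $(c_e)$, the corresponding refined series depend on at most $\rho$ parameters.

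Rescaling the coordinates on the lines, we may assume that on the chain over $N_e$ one node has coefficient $c_e$ and the others have coefficient $1$. Let $k$ be the number of blocks.

\smallskip
\noindent\emph{Step 1: the aspects.} Let $C$ be a component, of genus $g_C\leq1$, with incoming branch $p$ and outgoing branch $p'$. View its aspect as a space of sections of a line bundle $L_C$, with basis $f_0,\dots,f_r$ as above. Let $D_i$ be the divisor of zeros of $f_i$ away from $p$ and $p'$, and put $\nu_i:=\deg D_i$. If $C$ is elliptic, the $D_i$ are pairwise inequivalent, because $p-p'$ is not torsion. In particular, at most one $\nu_i$ is zero.

It follows that the variety $Q_C$ of tuples $(L_C,D_0,\dots,D_r)$ has dimension $\sum\nu_i-rg_C$. This equals $\delta_C-(m^2-1)g_C$, where $\delta_C$ is the degree of the ramification on $C$. So $Q:=\prod Q_C$ has dimension $\rho+m^2-1$.

Say that $f_i$ and $f_j$ \emph{cross} if one of them has the larger order at both branches. Let $\iota$ be the total number of crossing pairs on all components. For each such pair we may add to one member a multiple of the other, without changing any leading term. So the map from $Q$ to refined series has fibers of dimension $\iota$.

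The number $\iota$ is also the sum of the codimensions of the Bruhat cells of the $\n_j$. The points of $\mathcal H_0$ which lie in these cells and satisfy \eqref{eq:block} form a set of codimension at most $\iota+k-1$. By Proposition~\ref{prop:fold} and Lemma~\ref{lem:blocks}(1), this set lies in $Z_\gamma$. Hence
\begin{equation}\label{eq:GB}
\iota+k-1\geq m^2-1.
\end{equation}

We will show that, when the $L_C$ are fixed, the equations \eqref{eq:block} impose $k$ independent conditions on the $D_i$, the $c_e$ and $\mu$. Then, for general $(c_e)$, the solutions in $Q$ have dimension at most $\dim Q-(k-1)$. They form a union of fibers of dimension $\iota$. By \eqref{eq:GB}, the series depend on at most $\rho$ parameters, as required.

\smallskip
\noindent\emph{Step 2: rigid blocks.} Call $f_i$ \emph{free} if $\lambda_i$ is nonconstant as $D_i$ moves in its linear system. It fails to be free only if $C$ is rational and $\nu_i=0$, or $C$ is elliptic and either $\nu_i\leq1$ or $D_i\sim p+p'$. Call a block \emph{rigid} if it has no free member on any component.

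The equation of a nonrigid block involves a nonconstant function of a divisor $D_i$ that appears in no other equation. The equations of the rigid blocks involve only the $c_e$ and $\mu$. So it is enough to show that the characters $\mu^{-|\beta|}\prod c_e^{A_\beta(e)}$, for $\beta$ rigid, are independent.

Suppose not. Then there are real weights $\theta_\beta$ on the rigid blocks, not all zero, with $\sum\theta_\beta|\beta|=0$ and with $\sum\theta_\beta A_\beta=0$ at one node of each chain.

Call the $a_i(e)$, for $e$ oriented along the cycle, the \emph{slopes} at $e$. Across a component, the slope carried by $f_i$ changes by a constant minus $\nu_i$. Two members cross exactly when their slopes change order. Members of rigid blocks have $\nu_i=0$ on the lines, so $\sum\theta_\beta A_\beta=0$ at every node. Therefore, on each elliptic component,
\begin{equation}\label{eq:theta}
\sum\theta(f_i)(\nu_i-1)=0,
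\end{equation}
where the sum is over the members of rigid blocks and $\theta(f_i)$ is the weight of the block of $f_i$.

If two such members cross, their $\nu_i$ differ by at least $2$. So the component is elliptic, these $\nu_i$ are $0$ and $2$, and the two slopes are consecutive integers. All other members of rigid blocks have $\nu_i=1$, as the $D_i$ are inequivalent. By \eqref{eq:theta}, the two crossing members have the same weight.

List the slopes in rigid blocks in increasing order, and let $m'$ be their number. We have shown that the sequence of their weights is the same at every node. It is not constant, since its sum is zero. Choose $0<w<m'$ such that its $w$-th and $(w+1)$-st terms differ. Then none of the $w$ lowest of these slopes ever crosses one of the others.

\smallskip
\noindent\emph{Step 3: a contradiction.} Restrict the identity of Lemma~\ref{lem:blocks}(2) to the rigid blocks. We get a scalar matrix of size $m'$ of the form $\prod_jg_j\Delta_j$, where $g_j=u_j(\n_jJ)(Ju_j'J)$ and $\Delta_j$ is diagonal with increasing exponents.

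By Step~2, the monomial matrix $\n_jJ$ preserves the first $w$ coordinates. Modulo $\tau$, the matrix $u_j$ is lower and $Ju_j'J$ is upper unitriangular. So the leading principal $w\times w$ minor of $g_j$ is a unit. Up to a scalar, $\bigwedge^w\Delta_j$ reduces modulo $\tau$ to the projection onto the first basis vector. Hence $\bigwedge^w\prod_jg_j\Delta_j$ reduces, up to a scalar, to a matrix of rank exactly one. Its size is $\binom{m'}w\geq2$, so it is not a scalar.

This contradiction proves the dimension bound. The last statement of Theorem~D follows from Theorem~B. \qed

\section{Exact linked series}\label{sec:linked}

\subsection{Setting}
Let $\X$ be a regular smoothing over $R$ of a curve $X$ with smooth components, and assume $|V|\geq2$. The line bundle $\cO_f:=\cO_\X(\sum f(v)X_v)$ depends only on the class of $f$ in $\Z^V/\Z(1,\dots,1)$, the cut lattice of~\cite{AE20}. This lattice grades the rings
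\[
S:=R[x_v\,|\,v\in V]\Big/\Bigl(\prod x_v-t\Bigr)\qquad\text{and}\qquad\ol S:=S/tS,
\]
whose graded pieces are free of rank one over $R$ and $\C$, respectively. For a line bundle $L$ on $X$, the sum $\Gamma(L):=\bigoplus_fH^0(X,L\otimes\cO_f)$ is a graded $\ol S$-module, with $x_v$ acting by the canonical section of $\cO_\X(X_v)$. Put $x_I:=\prod_{v\in I}x_v$ for $I\subseteq V$.

\begin{defi}[Exact linked series]
An \emph{exact linked series} of degree $d$ and rank $r$ is a line bundle $L$ of degree $d$ with a finitely generated graded submodule $M\subset\Gamma(L)$, such that $\dim M_f=m$ for all $f$ and the kernel of $x_I$ on $M$ is $x_{V-I}M$ for all $I$.

It is \emph{smoothable} if, after a finite base change, there are an extension $\cL$ of $L$ and a linear series $W\subset H^0(\cL_K)$ such that each $M_f$ is the reduction of $W\cap H^0(\cL\otimes\cO_f)$.
\end{defi}

Its \emph{deformation space} parametrizes deformations of the pair $(L,M)$ on the fixed curve $X$. It is the formal germ of the scheme of linked series over any sufficiently large finite set of multidegrees. Below, $\Hom$ and $\Ext$ are taken in degree zero.

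\begin{lemma}\label{lem:pd}
The module $M$ of an exact linked series has projective dimension at most $\min(r,|V|-2)$ over $\ol S$.
\end{lemma}

\begin{proof}
Fix a degree $f$ and put $M^I:=(x_IM)_f$. By exactness, $M^I$ is the space of sections in $M_f$ vanishing on the $X_v$ for $v\in I$. So $M^I=\bigcap_{v\in I}M^{\{v\}}$. Let $C_\bullet$ be the complex with $C_i=\bigoplus_{|I|=i}M^I$ and signed inclusions as differentials.

Fix $o\in V$. The module $\ol S/(x_o)$ has a periodic resolution by $x_o$ and $x_{V-o}$, so by exactness its higher $\Tor$ groups with $M$ vanish. Hence $\Tor(M,\C)$ is the Koszul homology of $M/x_oM$ with respect to the other variables. These act injectively, because $M/x_oM$ consists of sections over $X_o$. It follows that $\Tor_i(M,\C)=0$ for $i\geq|V|-1$. It also follows that in degree $f$ the Koszul complex has terms $M^I/M^{I\cup\{o\}}$, for $o\notin I$. So it is quasi-isomorphic to $C_\bullet$.

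It remains to show that $H_i(C_\bullet)=0$ for $i>r$. Let $\mathcal P$ be the poset of the nonzero subspaces $M^I$. For a functor $\Phi$ from $\mathcal P$ to vector spaces, with $\Phi(0):=0$, form the complex with terms $\bigoplus_{|I|=i}\Phi(M^I)$. This construction is exact in $\Phi$. For the functor represented by $F\in\mathcal P$, it gives the augmented chain complex of the simplex $\{v\,|\,F\subseteq M^{\{v\}}\}$, which has no homology in positive degree.

If $\Phi$ vanishes on subspaces of dimension less than $j$, it is the quotient of a sum of representable functors by a functor vanishing on subspaces of dimension at most $j$. Dimensions in $\mathcal P$ range from $1$ to $r+1$. So the tautological functor has a resolution of length $r$ by sums of representable functors, and we are done.
\end{proof}

\subsection{Proof of Theorem~E(1)}
By Lemma~\ref{lem:pd}, $M$ has a graded free resolution of length at most two. Put $\epsilon_i:=\dim\Ext^i(M,M)$. Every graded piece of $\ol S$ has dimension one, so the alternating sum of the ranks in the resolution is $m$. Therefore
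\begin{equation}\label{eq:euler}
\epsilon_0-\epsilon_1+\epsilon_2=m^2.
\end{equation}

No nonzero element of $M$ is killed by two distinct variables. By the Auslander--Buchsbaum formula, $M$ is free at the primes $(x_u,x_v)$ and $(x_v)$. Being graded, it is locally free wherever at most two variables vanish. Replace each summand $\ol S(f)$ in the resolution by $\cO_f|_X$. We obtain a resolution of a vector bundle $\mathcal M$ on $X$, of rank $m$ and degree $0$, with $\Hom(M,\Gamma(L))=\Hom(\mathcal M,L)$. Let $\varphi\colon\mathcal M\to L$ correspond to the inclusion, and put $h^i:=h^i(\mathcal M^\vee\otimes L)$.

The flat graded deformations of $M$ as an $S$-module have a hull defined by $\epsilon_2$ equations in $\epsilon_1$ variables over $R$. The resolution lifts to the hull, and so does $\mathcal M$. Adjoin $g$ variables for the deformations of $L$. The direct image of the deformation of $\mathcal M^\vee\otimes L$ is then computed by a complex of free modules of ranks $h^0$ and $h^1$. So the lifts of $\varphi$ are parametrized by $h^0$ more variables and $h^1$ more equations. By \eqref{eq:euler} and Riemann--Roch, the resulting complete local $R$-algebra $H$ satisfies
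\[
\dim H\geq1+\epsilon_1-\epsilon_2+g+m(d+1-g)=1+\epsilon_0+\rho.
\]

The formal spectrum of $H/tH$ maps to the deformation space of $(L,M)$. A tangent vector to the fiber of this map deforms neither $M$ nor $L$, and changes $\varphi$ by an endomorphism of $M$. So the fiber has dimension at most $\epsilon_0$, and by hypothesis $\dim H/tH\leq\rho+\epsilon_0$.

Thus $t$ is not nilpotent in $H$, and there is a local $R$-homomorphism $H\to\C[[t^{1/n}]]$ for some $n$. It gives a line bundle $\cL$ and compatible free submodules $\wt M_f\subset H^0(\cL\otimes\cO_f)$ of rank $m$, reducing to the $M_f$. On the generic fiber the $x_v$ are invertible, so all the $\wt M_f$ span the same linear series $W$. This smooths $(L,M)$. \qed

\subsection{Proof of Theorem~E(2)}
Let $|V|=5$, so that $\ol S$ is a hypersurface ring of dimension four. By Tate's construction~\cite{Tat57}, the minimal resolution $G_\bullet$ of $\C$ over $\ol S$ is the tensor product of two algebras. The first is an exterior algebra on five generators of homological degree one, with the degrees of the $x_v$. The second is a divided power algebra on one generator $\eta$ of homological degree two, with the degree of $x_V$, which is zero.

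Thus $G_0,\dots,G_3$ have ranks $1,5,11,15$. Among the generators of $G_1,G_2,G_3$, only $\eta$ has degree zero. Since $\ol S$ has depth four, the dual complex
\[
0\to G_0^*\to G_1^*\to G_2^*\to G_3^*\to G_4^*
\]
is exact. Let $N\subset G_4^*$ be the image of $G_3^*$. It has a minimal resolution of length three, and its graded pieces have dimension $15-11+5-1=8$.

For every graded module $N'$ and $i\geq1$, we have $\Ext^i(N,N')=\Tor_{3-i}(\C,N')_0$. For $i=1,2,3$ this gives dimensions $0,0,1$ when $N'=\ol S$. It gives dimensions $0,1,0$ when $N'=N$, because $\Tor_{3-i}(\C,N)=G_i^*\otimes\C$. Comparing Euler characteristics,
\[
\dim\Hom(N,\ol S)=9,\qquad\dim\Hom(N,N)=63.
\]
Put $M:=N\oplus\ol S$. Its graded pieces have dimension $9$, and
\begin{gather*}
\Ext^1(M,M)=0,\qquad\dim\Hom(M,M)=63+9+8+1=81,\\
\Ext^1(M,\ol S)=0,\qquad\dim\Hom(M,\ol S)=10.
\end{gather*}

As $M$ has finite projective dimension, tensoring it with the periodic resolutions of the $\ol S/(x_I)$ shows that it satisfies the exactness condition. Let $L$ be sufficiently ample. The free module $G_4^*\oplus\ol S$ embeds in $\Gamma(L)$: send its generators to sections which are linearly independent on each component, after generically trivializing the $\cO_f$ there by monomials. This makes $(L,M)$ an exact linked series of rank $8$.

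We may also assume $H^1(\mathcal M^\vee\otimes L)=0$. The module $M$ is rigid, and the deformations of $L$ and $\varphi$ are unobstructed. So the deformation space of $(L,M)$ is smooth, of dimension
\[
g+9(d+1-g)-81=\rho.
\]

Suppose $(L,M)$ is smoothable. Then $M$ lifts to a flat graded module $\wt M$ over $S':=S\otimes\C[[\tau]]$, and its resolution lifts too. Since $\Ext^1(M,\ol S)=0$, the module $\Hom(\wt M,S')$ is free of rank $10$ over $\C[[\tau]]$. But after inverting $\tau$, every $x_v$ is a unit and $\wt M$ is free of rank $9$. So this rank is $9$, a contradiction. \qed

\end{document}
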